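\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\square$\par\medskip}

\newcommand{\A}{\mathcal A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\PSL}{\mathit{PSL}(2,\R)}

\begin{document}

\title{Equivalence of M\"obius covariant nets and Wightman fields with
polynomial energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every M\"obius covariant local net on the circle is generated by Wightman
fields. The fields obey polynomial energy bounds with constants that do not
depend on the net. No diffeomorphism symmetry, phase space condition or
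finiteness of multiplicities is assumed.

Conversely, Wightman fields with polynomial energy bounds of any order generate
a local net, in every spacetime dimension. Hence M\"obius covariant nets
correspond bijectively to energy-bounded unitary M\"obius vertex algebras with
complete weight spaces. If the net is diffeomorphism covariant, the fields act,
with the same bounds, in all its locally normal representations.
\\[1mm]
AMS Subject classification (2020): 81T05, 81T40, 17B69, 47B25
\end{abstract}

\section{Introduction}

A chiral conformal theory can be described by a net of von Neumann algebras or
by pointlike fields. Models are mostly constructed in the second language and
analysed in the first. We prove that the two descriptions are equivalent,
provided the fields are required to satisfy polynomial energy bounds.

The passage from nets to fields was taken up by Fredenhagen and J\"or\ss{}
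\cite{FJ96}. To each quasi-primary vector of a M\"obius covariant net they
attached closed operators affiliated with the local algebras. They left open
whether these operators have a common invariant domain, that is, whether they
can be multiplied. Carpi, Kawahigashi, Longo and Weiner \cite{CKLW18} obtained a
vertex operator algebra from a diffeomorphism covariant net under the hypothesis
of energy bounds, and conjectured that the hypothesis is superfluous. Henriques
and Tener \cite{HT25,HT26} have since constructed a unitary vertex operator
algebra for every diffeomorphism covariant net. Their method rests on the
semigroup of annuli, hence on the stress-energy tensor, and their theorem does
not include polynomial energy bounds. Other constructions of pointlike fields
assume a phase space condition \cite{Bos05}. We use M\"obius covariance alone.
Thus we also cover infinite tensor products and theories without a stress-energy
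tensor, such as those of \cite{GLW98}.

In the passage from fields to nets, the difficulty is that operators which
commute on a domain may generate non-commuting von Neumann algebras. Linear
energy bounds exclude this \cite{DF77}. For bounds of higher order the general
criteria known to us need further hypotheses \cite{DSW86,BY90,CTW22}; see also
\cite{HT26b}, and \cite{OAI26} for strongly rational vertex operator algebras.
We show that no further hypothesis is needed.

Finally we turn to representations. D'Antoni, Fredenhagen and K\"oster
\cite{DFK04} showed that diffeomorphism symmetry makes all locally normal
representations M\"obius covariant, whatever their index. We show that all
pointlike fields of the theory act in these representations as well.

\medskip
A {\em M\"obius covariant net} $\A$ is an isotonous family of von Neumann
algebras $\A(I)$ on a Hilbert space $\Hi$, indexed by the open, non-empty,
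non-dense intervals of $S^1$. Algebras of disjoint intervals commute. The family
is covariant under a strongly continuous unitary representation $U$ of $\PSL$
with $L_0\ge0$. The $U$-invariant vectors are the multiples of a unit vector
$\Omega$, which is cyclic. We write $\omega=\langle\Omega,\cdot\,\Omega\rangle$.
Such a net has the Reeh--Schlieder and Bisognano--Wichmann properties
\cite{BGL93,GF93}.

We identify $S^1\setminus\{-1\}$ with $\R$ through $z=(1+is)/(1-is)$.
Translations are generated by $P=L_0+\frac12(L_1+L_{-1})\ge0$, and $D(\lambda)$
denotes the dilation by $\lambda>0$. The modular objects of
$(\A(0,\infty),\Omega)$ are $\Delta^{it}=D(e^{-2\pi t})$ and a conjugation $J$
which implements $s\mapsto-s$ and commutes with $L_0$ and $L_{\pm1}$. Using $J$
we extend $U$ to all affine maps of $\R$, the decreasing ones acting
antiunitarily.

For $x\in\A(0,1)$, $\lambda>0$ and $a,b\in\R$ put
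\begin{gather*}
\delta_\lambda(x)=D(\lambda)xD(\lambda)^*,\qquad
\delta_{-\lambda}(x)=J\delta_\lambda(x^*)J,\qquad \delta_0(x)=\omega(x)1,\\
x[a,b]=e^{iaP}\delta_{b-a}(x)e^{-iaP}.
\end{gather*}
The operator $x[a,b]$ is localised between $a$ and $b$. If $x=x^*$ and $a\ne b$,
it equals $U(g)xU(g)^{-1}$, where $g$ is the affine map with $g(0)=a$ and
$g(1)=b$. The function $\lambda\mapsto\delta_\lambda(x)$ is weakly continuous on
$\R$. At $0$ this holds because $D(\lambda)$ tends weakly to the projection onto
$\C\Omega$ and $\Omega$ is cyclic for $\A(-1,1)'$.

Our starting point is that both end points may be made complex. Let $\Sigma$ be
the strip $0\le\im z\le1$.

\begin{prop}\label{strip}
For $x\in\A(0,1)$ there is a weakly continuous function
$F_x:\Sigma\times\Sigma\to B(\Hi)$, bounded by $\|x\|$, which is holomorphic in
the interior of $\Sigma$ in either variable when the other is fixed, and satisfies
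\[
F_x(a,a+\lambda)=e^{iaP}\delta_\lambda(x)e^{-(1+ia)P},\qquad
a\in\Sigma,\ \lambda\in\R .
\]
In particular $F_x(a,b)=x[a,b]e^{-P}$ for real $a,b$, and
$F_x(a,a)=\omega(x)e^{-P}$.
\end{prop}

\begin{pf}
The modular objects of $\A(1,\infty)$ are $\Delta_1=e^{iP}\Delta e^{-iP}$ and
$J_1=Je^{-2iP}$. Every $y\in\A(1,\infty)$ commutes with $x$, so
\[
\Delta^{1/2}xy\Omega=Jx^*y^*\Omega=Jx^*J_1\Delta_1^{1/2}y\Omega .
\]
Hence $\Delta^{1/2}x\supset Jx^*J_1\Delta_1^{1/2}$. Apply the three lines
theorem to matrix elements between vectors of bounded spectrum for $\log\Delta$
and $\log\Delta_1$. It shows that $\Delta^zx\Delta_1^{-z}$ defines a weakly
continuous function on $0\le\operatorname{Re}z\le\frac12$, holomorphic inside
and bounded by $\|x\|$. Put
\[
K_x(\lambda)=\Delta^zx\Delta_1^{-z}e^{iP},\qquad\lambda=e^{2\pi iz}.
\]
This is a bounded holomorphic function on the upper half plane. With
$\mu=e^{-2\pi t}$, its values at $z=it$ and $z=\frac12+it$ are
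\[
D(\mu)xe^{iP}D(\mu)^*=\delta_\mu(x)e^{i\mu P},\qquad
D(\mu)Jx^*Je^{-iP}D(\mu)^*=\delta_{-\mu}(x)e^{-i\mu P}.
\]
So $K_x$ is the Poisson integral of the weakly continuous function
$\delta_\lambda(x)e^{i\lambda P}$, and it is weakly continuous on the closed
half plane, including the origin. Now define
\[
F_x(a,b)=\begin{cases}
e^{iaP}\,K_x(b-a)\,e^{-(1+ib)P},&\im b\ge\im a,\\[1mm]
e^{ibP}\,K_{x^*}(\bar b-\bar a)^*\,e^{-(1+ia)P},&\im b\le\im a.
\end{cases}
\]
The outer factors are contractions. For real $b-a$ both lines reduce to the
formula in the statement, and Morera's theorem gives holomorphy across
$\im a=\im b$.
\end{pf}

{\em Remark:} Analyticity of products such as $\Delta^zx\Delta_1^{-z}$ is a
familiar tool, see \cite{Bor95,BDL07}. Geometrically, $F_x$ places $x$ on a
segment in the Euclidean plane. With diffeomorphism symmetry, Henriques and
Tener \cite{HT25,HT26} place observables on arbitrary arcs. Our use of the
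diagonal $a=b$ is a substitute for their averaging over rotations.

\medskip
Put $G_x(\lambda)=F_x(\frac i2,\frac i2+\lambda)$. This function is holomorphic
for $|\im\lambda|<\frac12$, bounded by $\|x\|$, and linear in $x$. For real
$\lambda$ and $\beta>0$,
\begin{equation}\label{scale}
e^{-\beta P}\delta_\lambda(x)e^{-\beta P}
=D(2\beta)\,G_x(\lambda/2\beta)\,D(2\beta)^* .
\end{equation}
Therefore $\delta_\lambda(x)$, regarded as a form on the vectors of bounded
$P$-spectrum, has a Taylor series $\sum_n\lambda^n\Phi_n(x)$. For a form $X$ we
write
\[
|X|_\beta=\|e^{-\beta P}Xe^{-\beta P}\|,\qquad
\|X\|_k=\|(1+P)^{-k}X(1+P)^{-k}\| .
\]
By (\ref{scale}) and Cauchy's estimate,
\begin{equation}\label{cauchy}
|\Phi_n(x)|_\beta=(2\beta)^{-n}\,\|G_x^{(n)}(0)\|/n!\;\le\;\beta^{-n}\|x\| .
\end{equation}

Following Fredenhagen and Hertel \cite{FH81}, we call a form on $\Dom P^k$ a
{\em point field of order $k$} if it is the $\|\cdot\|_k$-limit of operators
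$y_j\in\A(-\varepsilon_j,\varepsilon_j)$ with $\varepsilon_j\to0$. The point
fields of order $k$ form a Banach space which is closed under adjoints.
Constants named $C$ are absolute, and constants named $C_n$ depend on $n$ only.
Their values may change from line to line.

\begin{prop}\label{taylor}
$\Phi_n(x)$ is a point field of order $n+2$. It satisfies
$\|\Phi_n(x)\|_{n+2}\le C_n\|G_x^{(n)}(0)\|$ and
$\Phi_n(x)^*=(-1)^nJ\Phi_n(x)J$.
\end{prop}

\begin{pf}
Suppose $|X|_\beta\le c\beta^{-l}$ for all $\beta>0$. Then
$\|e^{-sP}Xe^{-tP}\|\le c\min(s,t)^{-l}$. Inserting
$(k-1)!\,(1+P)^{-k}=\int_0^\infty s^{k-1}e^{-s}e^{-sP}ds$ on both sides of $X$
gives
\begin{equation}\label{laplace}
\|X\|_k\le C_k\,c\qquad(0\le l\le k-1).
\end{equation}
With (\ref{cauchy}) this proves the norm bound. The formula for the adjoint
follows from $\delta_{-\lambda}(x)=J\delta_\lambda(x)^*J$.

Since $\Phi_0(x)=\omega(x)1$, it remains to approximate $\Phi_n(x)$ for $n\ge1$.
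For $\lambda>0$ let
\[
y_\lambda=\frac1{n!\,\lambda^n}\sum_{j=0}^n(-1)^{n-j}\binom nj\delta_{j\lambda}(x)
\in\A(0,n\lambda).
\]
We claim that $|y_\lambda-\Phi_n(x)|_\beta\le C_n\lambda\beta^{-n-1}\|x\|$. If
$n\lambda\le\beta/2$, insert the Taylor series. The terms of degree below $n$
cancel, degree $n$ gives $\Phi_n(x)$, and (\ref{cauchy}) bounds the rest. If
$n\lambda>\beta/2$, then $y_\lambda$ and $\Phi_n(x)$ obey the bound separately.
By (\ref{laplace}), $\|y_\lambda-\Phi_n(x)\|_{n+2}\to0$ as $\lambda\to0$.
\end{pf}

\section{Obtaining the fields}

Every local observable thus yields a sequence of point fields. We want a field
for every quasi-primary vector, with a bound in terms of that vector. For this
we replace the operator norm in (\ref{cauchy}) by vacuum norms, at the cost of
an average over the end points. Let $\tilde x\in\A(0,1)$ be the mean of $x[s,t]$
over the square $Q=[0,\frac14]\times[\frac34,1]$.

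\begin{lemma}\label{ltwo}
There are absolute constants $r>0$ and $C$ such that
\[
\|G_{\tilde x}(\lambda)\|\le C\,(\|x\Omega\|+\|x^*\Omega\|),\qquad
x\in\A(0,1),\ |\lambda|\le r .
\]
\end{lemma}

\begin{pf}
Seen from $z_0=i/50$, each real half axis has harmonic measure $0.49$ in
$\Sigma$. Fix $0<\varepsilon<1<R$ such that the harmonic measure $\nu$ of
$[\varepsilon,R]$ satisfies $\nu^2\ge2/9$. Put
$S=[-R,-\varepsilon]\cup[\varepsilon,R]$.

We first treat a projection $p\ne0$ in $\A(0,1)$. Let
\[
y=\delta_\varepsilon(\tilde p)\in\A(0,\varepsilon),\qquad
m=\|y^{1/2}e^{-P}\|\le1,\qquad \eta=2(8R/\varepsilon)^2\,\omega(p).
\]
We shall prove
\begin{equation}\label{small}
m^2\le C\,\omega(p)^{4/5},
\end{equation}
and may assume $\eta\le1$. The positive operator
$\bar p=\int_0^1\!\int_0^1p[s,t]\,ds\,dt$ lies in $\A(0,1)$, and
$\omega(\bar p)=\omega(p)$. Let $q$ be its spectral projection for
$[0,2\omega(p)]$. Markov's inequality gives $\omega(q)\ge\frac12$.

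Let $a,b\in S$. If they have the same sign, $q[a,b]$ commutes with $y$, so
\[
\|y^{1/2}F_q(a,b)\|\le m .
\]
If they have opposite signs, let $g$ be the affine map with $g(0)=a$, $g(1)=b$.
Then $U(g)^{-1}yU(g)$ is the mean of $p[s,t]$ over a square in $[0,1]^2$ of side
at least $\varepsilon/8R$. It is therefore at most $(8R/\varepsilon)^2\bar p$,
and
\[
\|y^{1/2}F_q(a,b)\|^2\le\|q\,U(g)^{-1}yU(g)\,q\|\le\eta .
\]
On all of $\Sigma\times\Sigma$ we have $\|y^{1/2}F_q\|\le1$. We apply the two
constants theorem to matrix elements, one variable at a time. In the variable $a$
it gives $\|y^{1/2}F_q(z_0,b)\|\le(m\eta^{1/2})^\nu$ for every $b\in S$. In the
variable $b$ it then gives
\[
\frac m2\le\omega(q)\,m=\|y^{1/2}F_q(z_0,z_0)\|\le(m^2\eta)^{\nu^2}
\le(m^2\eta)^{2/9}.
\]
Hence $m^2\le2^{18/5}\eta^{4/5}$, which is (\ref{small}).

For $0<\lambda\le\varepsilon/2$, scaling shows that
$\|G_{\tilde p}(\lambda)\|=|y|_{\varepsilon/2\lambda}\le|y|_1=m^2$. Slit the disc
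$|\lambda|<\frac12$ along $[0,\varepsilon/2]$. The harmonic measure of the slit
tends to $1$ at the origin, so it is at least $5/6$ for $|\lambda|\le r$, with
$r$ absolute. As $\|G_{\tilde p}\|\le1$, we obtain
\[
\|G_{\tilde p}(\lambda)\|\le C\,\omega(p)^{2/3},\qquad|\lambda|\le r .
\]

Now let $x\ge0$, and let $p_s$ be its spectral projection for $(s,\infty)$. Then
$\omega(p_s)\le\|x\Omega\|^2/s^2$, and $x$ is the norm limit of
$\sum_{j\ge1}\tau\,p_{j\tau}$ as $\tau\to0$. So for $|\lambda|\le r$
\[
\|G_{\tilde x}(\lambda)\|\le C\int_0^\infty
\min\bigl\{1,(\|x\Omega\|/s)^{4/3}\bigr\}\,ds=4C\,\|x\Omega\| .
\]
For general $x$, apply this to the positive and negative parts of its real and
imaginary parts.
\end{pf}

Let $V_n=\ker(L_0-n)$, and let $V_\A$ be the algebraic direct sum of these
spaces. A vector $v\in V_n$ is {\em quasi-primary of weight $n$} if $L_1v=0$.
The space $V_\A$ is spanned by the vectors $L_{-1}^jv$ with $v$ quasi-primary.
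For a point field $\varphi$ we identify the functional
$\xi\mapsto\langle\xi,\varphi\Omega\rangle$ on $V_\A$ with an element
$\varphi\Omega$ of $\prod_nV_n$.

\begin{lemma}\label{primary}
For every quasi-primary $v$ of weight $n$ there is a point field $\varphi_v$ of
order $n+2$ with
\[
\|\varphi_v\|_{n+2}\le C_n\|v\|,\qquad
\varphi_v\Omega=e^{L_{-1}}v,\qquad
\varphi_v^*\Omega=e^{L_{-1}}v^*,\quad\text{where }v^*=(-1)^nJv .
\]
\end{lemma}

\begin{pf}
We may assume $n\ge1$ and $\|v\|=1$. We use the standard model of the
irreducible representation generated by $v$ \cite{FJ96,GLW98}. The space is
$L^2(\R_+,\kappa_np^{2n-1}dp)$, with a normalising constant $\kappa_n$. The
operator $P$ is multiplication by $p$, and
\[
(D(\lambda)\xi)(p)=\lambda^n\xi(\lambda p),\qquad
(e^{zL_{-1}}v)(p)=(1+z)^{-2n}e^{-p(1-z)/(1+z)}\quad(|z|<1).
\]
Letting $z\uparrow1$ identifies $e^{L_{-1}}v$ with the constant function $4^{-n}$.

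Fix once and for all $h\in C_c^\infty(0,1)$ with $h\ge0$ and $h\ne0$. Put
$\xi(p)=\hat h(p)=\int h(s)e^{ips}ds$. Let $\Delta_I$ be the modular operator of
$\A(0,1)$. By the Bisognano--Wichmann property, $\xi\in\Dom\Delta_I^{1/2}$ (see
\cite{FJ96} or \cite[App.~B]{CKLW18}), and the graph norm of $\xi$ depends only
on $n$. Choose $x_j\in\A(0,1)$ with $x_j\Omega\to\xi$ in this graph norm.

We have $\|x^*\Omega\|=\|\Delta_I^{1/2}x\Omega\|$. So by Lemma \ref{ltwo} the
functions $G_{\tilde x_j}$ converge uniformly on $|\lambda|\le r$ to a function
$G$ bounded by $C_n$. By Cauchy's estimate and Proposition \ref{taylor}, the
$\Phi_n(\tilde x_j)$ converge to a point field $\Phi$ with
$\|\Phi\|_{n+2}\le C_n$ and $\Phi^*=(-1)^nJ\Phi J$.

The vectors $\tilde x_j\Omega$ converge to $\hat k$, where $k(u)$ is the mean of
$(t-s)^{n-1}h(\frac{u-s}{t-s})$ over $Q$. For $0<\lambda<r$ it follows that
\[
G(\lambda)\Omega=e^{-P/2}D(\lambda)\hat k=\lambda^ne^{-p/2}\,\hat k(\lambda p).
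\]
The $n$-th Taylor coefficient of the left side is $e^{-P/2}\Phi\Omega$. Dividing
by $\lambda^n$ and letting $\lambda\to0$, we see that $\Phi\Omega$ is the
constant function $\hat k(0)$. This number is positive and depends only on $n$.
Take $\varphi_v=4^{-n}\Phi/\hat k(0)$.
\end{pf}

Next we smear point fields over the circle. For later use we do this in any
locally normal representation $\pi$ which is covariant under a positive energy
representation of the universal cover of $\PSL$. Point fields in $\pi$ are
defined as before, as limits of operators $\pi(y_j)$. Put $H=1+L_0$ and
$\D=\bigcap_s\Dom H^s$. For a point field $\varphi$ and $f\in C^\infty(S^1)$
define forms on $\D$ by
\[
\varphi(f)=\int_0^{2\pi}f(\theta)\,e^{i\theta L_0}\varphi\,e^{-i\theta L_0}\,
\frac{d\theta}{2\pi},\qquad \varphi_m=\varphi(e^{im\theta}).
\]
The integrand is periodic, since $e^{2\pi iL_0}$ commutes with the $\pi(y_j)$.
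We call a closable operator $X:\D\to\D$ {\em localised in $I$} if it commutes
with every $b\in\pi(\A(I))'$ that leaves $\D$ invariant.

\begin{lemma}\label{smear}
Let $\varphi$ be a point field of order $k$.
\begin{enumerate}
\item $\varphi_m$ and $\varphi(f)=\sum_m\hat f_m\varphi_m$ are operators from
$\D$ to $\D$, and $\varphi(f)^*\supset\varphi^*(\bar f)$. For $s=0,1,\dots$ and
$\xi\in\D$,
\[
\|H^s\varphi_m\xi\|\le C_k\,\|\varphi\|_k\,(1+|m|)^{s+k}\,\|H^{s+2k}\xi\| .
\]
\item If $\supp f\subset I$, then $\varphi(f)$ is localised in $I$. Smeared
point fields commute on $\D$ if the test functions have disjoint supports.
\item If $X$ is localised in $I_1$ and $\overline{I_1}\subset I$, then
$\overline X$ is affiliated with $\pi(\A(I))$. In the vacuum representation,
$X\Omega=0$ implies $X=0$.
\end{enumerate}
\end{lemma}

\begin{pf}
1. The operators $L_{\pm1}$ are bounded by $CH$ and shift $L_0$ by one unit, so
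$\|(1+P)^kH^{-k}\|\le C_k$. Hence $B=H^{-k}\varphi_mH^{-k}$ has norm at most
$C_k\|\varphi\|_k$. It satisfies $e^{i\theta H}Be^{-i\theta H}=e^{-im\theta}B$.
So $B$ preserves $\D$, and $H^s\varphi_m=B(H-m)^{s+k}H^k$ on $\D$. This gives the
estimate, and the other assertions follow.

2. Let $\varphi=\lim\pi(y_j)$. The estimate applies to $\varphi-\pi(y_j)$ as
well. So $\pi(y_j)(f)\to\varphi(f)$ pointwise on $\D$, and likewise for the
adjoints. For large $j$ the bounded operator $\pi(y_j)(f)$ lies in $\pi(\A(I))$.
Both claims follow, the second after a partition of unity.

3. Let $b\in\pi(\A(I))'$. Average $e^{i\theta L_0}be^{-i\theta L_0}$ against
smooth approximate delta functions. The resulting operators $b_j$ preserve $\D$,
eventually commute with $\pi(\A(I_1))$, and converge strongly to $b$. From
$Xb_j\xi=b_jX\xi$ we get $b\overline X\subset\overline Xb$. If $X\Omega=0$, the
closed operator $\overline X$ vanishes on the dense subspace $\A(I)'\Omega$.
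\end{pf}

In particular, a point field $\varphi$ in the vacuum representation is
determined by $\varphi\Omega$. So $\varphi_v$ is linear in $v$, and
$\varphi_v^*=\varphi_{v^*}$.

By a {\em unitary M\"obius vertex algebra} (cf.\ \cite{RTT22}) we mean a vertex
algebra $V=\bigoplus_{n\ge0}V_n$ with a scalar product and a unitary action
$L_{-1},L_0,L_1$ of $\mathfrak{sl}_2$, subject to the following conditions. The
grading is given by $L_0$, the translation operator is $L_{-1}$, and
$V_0=\C\Omega$ with $\|\Omega\|=1$. For quasi-primary $v$ of weight $n$, the
modes of $Y(v,z)=\sum_mv_mz^{-m-n}$ satisfy
\begin{equation}\label{cov}
[L_k,v_m]=((n-1)k-m)\,v_{m+k},\qquad k=0,\pm1,
\end{equation}
and there is a quasi-primary $v^*$ of weight $n$ such that $(v^*)_{-m}$ is the
formal adjoint of $v_m$.

The $V_n$ may be infinite dimensional. We call $V$ {\em complete} if they are
Hilbert spaces. As in \cite{CKLW18}, $V$ is {\em energy-bounded} if for every
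quasi-primary $v$ there are $M,a,k$ with
$\|v_m\xi\|\le M(1+|m|)^a\|H^k\xi\|$ for all $m$ and $\xi\in V$. The smeared
fields $Y(v,f)=\sum_m\hat f_mv_m$ are then M\"obius covariant Wightman fields on
the invariant domain $\D$ in the Hilbert space completion of $V$. This is shown
in \cite[Ch.~6]{CKLW18}, by arguments that do not involve $\dim V_n$. We write
$\A_V(I)$ for the von Neumann algebra generated by the polar decompositions of
the closures of $Y(v,f)$, for $v$ quasi-primary and $\supp f\subset I$.

We can now state the main result. Its second part uses Lemma \ref{commute} of
the appendix.

\begin{theo}\label{main}
\begin{enumerate}
\item Let $\A$ be a M\"obius covariant net. Then $V_\A$, with its given vacuum,
scalar product and $\mathfrak{sl}_2$ action, has a unique structure of
energy-bounded unitary M\"obius vertex algebra with $\A_{V_\A}=\A$. For
quasi-primary $v$ of weight $n$,
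\begin{equation}\label{bound}
\|v_m\xi\|\le C_n\,\|v\|\,(1+|m|)^{n+2}\,\|(1+L_0)^{2n+4}\xi\| ,
\end{equation}
where $C_n$ does not depend on $\A$.
\item Let $V$ be an energy-bounded unitary M\"obius vertex algebra. Then $\A_V$
is a M\"obius covariant net, and $V$ is a vertex subalgebra of $V_{\A_V}$, dense
in every weight space.
\end{enumerate}
Thus $\A\mapsto V_\A$ and $V\mapsto\A_V$ are mutually inverse bijections between
M\"obius covariant nets and complete energy-bounded unitary M\"obius vertex
algebras.
\end{theo}

\begin{pf}
1. Put $v_m=(\varphi_v)_m$, so that $Y(v,f)=\varphi_v(f)$. Lemmas \ref{primary}
and \ref{smear} give (\ref{bound}), the relation for adjoints, and
$Y(v,z)\Omega=e^{zL_{-1}}v$. The mode $v_m$ maps $V_l$ into $V_{l-m}$.

For $g\in\PSL$ let $f_g=((g')^{n-1}f)\circ g^{-1}$, the derivative being taken
in the angle variable. The identity $U(g)Y(v,f)\Omega=Y(v,f_g)\Omega$ involves
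only the lowest weight representation generated by $v$, where it is the usual
transformation law. If $\supp f\subset I$, both $U(g)Y(v,f)U(g)^*$ and
$Y(v,f_g)$ are localised in $gI$. They coincide by part 3 of Lemma \ref{smear}.
A partition of unity extends this to all $f$, and differentiation in $g$ gives
(\ref{cov}).

Let $v,w$ be quasi-primary and $\xi,\eta\in V_\A$. The distribution
$\langle\xi,[Y(v,z),Y(w,z')]\eta\rangle$ on $S^1\times S^1$ is supported on the
diagonal. By Lemma \ref{smear} its order has a bound independent of $\xi$ and
$\eta$. So $(z-z')^N[Y(v,z),Y(w,z')]=0$ for some $N$. The vectors $v_m\Omega$
span $V_\A$. The existence theorem \cite[Thm.~4.5]{Kac98} now provides a unique
vertex algebra structure with these fields.

By Lemma \ref{smear}, $\A_{V_\A}$ is a covariant subnet of $\A$. Its cyclic
subspace contains all $Y(v,f)\Omega$, hence equals $\Hi$. By the
Reeh--Schlieder theorem $\Omega$ is cyclic for $\A_{V_\A}(I)$. This algebra is
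invariant under the modular group of $\A(I)$, so it equals $\A(I)$ by Takesaki's
theorem.

In any other structure with the stated properties, $Y(v,f)$ is localised in
$I\supset\supp f$ and has the same value on $\Omega$. Uniqueness follows from
part 3 of Lemma \ref{smear}.

2. The $\mathfrak{sl}_2$ action integrates to a positive energy representation
of $\PSL$ with invariant subspace $\C\Omega$. Isotony and covariance of $\A_V$
are clear. The vacuum is cyclic because $Y(v,f)\Omega$ lies in the closure of
$\A_V(I)\Omega$ when $\supp f\subset I$.

For locality let $X=Y(v,f)$ and $Z=Y(w,g)$, with $f$ and $g$ of disjoint
supports. The iterated commutators of $H$ with $Z$ are
$Z_l=Y(w,(i\partial_\theta)^lg)$. By locality of $V$ they commute with $X$ and
with its formal adjoint $Y(v^*,\bar f)$. The energy bound for $w$ implies
$\|H^sw_m\xi\|\le M(1+|m|)^{a+s}\|H^{s+k}\xi\|$, and similarly for $w^*$, $v$
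and $v^*$. So $X$ and all $Z_l$ have a common degree in the sense of the
appendix. By Lemma \ref{commute}, $\A_V$ is local.

The fields of $V$ and the fields which part 1 attaches to $\A_V$ have the same
localisation and agree on $\Omega$. Hence they agree on $\D$.
\end{pf}

Three consequences deserve mention.

First, an energy bound of any order on the fields of a unitary M\"obius vertex
algebra implies the bound (\ref{bound}). In particular the structure constants
$\langle u,v_mw\rangle$ of unit vectors of given weights are bounded uniformly
over all these theories.

Second, let $\A$ be diffeomorphism covariant. Its stress-energy tensor is the
field of $L_{-2}\Omega$, by Lemma \ref{smear}, and the $V_n$ are finite
dimensional by \cite{HT26}. So $V_\A$ is a strongly local vertex operator
algebra in the sense of \cite{CKLW18}. This proves Conjecture 9.4 of that
memoir in its original form, with energy bounds.

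Third, Conjecture 8.18 of \cite{CKLW18}, that every simple unitary vertex
operator algebra is strongly local, is reduced to the existence of energy
bounds. We do not prove that all unitary M\"obius vertex algebras are
energy-bounded.

\section{Obtaining the modules}

From now on $\A$ is diffeomorphism covariant with central charge $c$, and $\pi$
is a locally normal representation. By \cite{DFK04}, $\pi$ is covariant under a
representation $U_\pi$ of the universal cover of $\PSL$, which is built from
localised diffeomorphisms. Its energy is positive \cite{Wei06}. We write $P_\pi$
for its generator of translations.

Let $T(w)$ be the stress-energy tensor smeared with the vector field
$w(s)\partial_s$, so that $T(1)=P$. We use two known facts.

First, let $\gamma$ be a diffeomorphism of $S^1$ which is affine near $\infty$,
and let $w=1/\gamma'$. Then \cite{FH05}
\begin{equation}\label{schwarz}
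U(\gamma)^*PU(\gamma)=T(w)+\sigma(w),\qquad
\sigma(w)=\frac c{48\pi}\int_{w>0}\frac{w'^2}{w}\,ds .
\end{equation}

Second, the restriction of $\pi$ to the Virasoro subnet is a direct sum of
direct integrals of lowest weight representations \cite{Car04},
\cite[Sect.~7]{HT25b}. So $\pi$ carries a stress-energy tensor $T_\pi$, with
$T_\pi(w)=\pi(T(w))$ for localised $w$ and $T_\pi(1)=P_\pi$. It obeys
$\|T_\pi(w)\xi\|\le r_c\|w\|_{3/2}\|H\xi\|$ \cite{CW05}. Here $r_c$ depends only
on $c$, and $\|w\|_{3/2}=\sum_m(1+|m|^{3/2})|\hat w_m|$ is formed with the
Fourier coefficients of the vector field on the circle.

The next lemma uses the stretching diffeomorphisms with which Fewster and
Hollands \cite{FH05} proved their energy inequality.

\begin{lemma}\label{transfer}
If $x\in\A(-1,1)$ and $F$ is a bounded continuous function on $\R$, then
$\|F(P_\pi)\pi(x)F(P_\pi)\|\le\|F(P)xF(P)\|$.
\end{lemma}

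\begin{pf}
Let $\chi$ be the square of a function in $C_c^\infty(\R)$, with $0\le\chi\le1$
and $\chi=1$ on $[-1,1]$. Then $\sigma(\chi)<\infty$. Choose
$\rho\in C_c^\infty(\R)$ with $0\le\rho\le\frac12$ and with support disjoint
from $\supp\chi$, such that $\rho=\frac12$ on an interval whose length is the
measure of $\supp\chi$. For $0<\varepsilon<1$ put
\[
w_\varepsilon=\varepsilon+(1-\varepsilon)\chi-\varepsilon t\rho .
\]
By the intermediate value theorem we can choose $t\in[0,1]$ with
$\int(\varepsilon/w_\varepsilon-1)\,ds=0$. Then
$\gamma(s)=\int_0^sdu/w_\varepsilon(u)$ coincides with one and the same affine
map near $+\infty$ and $-\infty$. So $\gamma$ is a diffeomorphism of $S^1$. It
is the identity on $[-1,1]$, and hence $U(\gamma)$ commutes with $x$.

As $\varepsilon\to0$, $w_\varepsilon\to\chi$ as smooth vector fields on $S^1$,
and $\sigma(w_\varepsilon)\to\sigma(\chi)$ by dominated convergence. By
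(\ref{schwarz}), $U(\gamma)^*PU(\gamma)$ tends to $N=T(\chi)+\sigma(\chi)$ on the
common core $\D$, hence in the strong resolvent sense. Therefore
\[
\|F(N)xF(N)\|\le\|F(P)xF(P)\| .
\]
The operator on the left is local, and we apply $\pi$ to it. This replaces $x$
by $\pi(x)$ and $N$ by $T_\pi(\chi)+\sigma(\chi)$.

Finally replace $\chi$ by $\chi_R=\chi(\cdot/R)$ and let $R\to\infty$. We have
$\sigma(\chi_R)=\sigma(\chi)/R$. In the coordinate $u=-1/s$ the vector field
$(1-\chi_R)\partial_s$ has the form $R^{-2}\psi(Ru)\partial_u$ with a fixed
$\psi\in C_c^\infty(\R)$, so $\|1-\chi_R\|_{3/2}=O(R^{-1/2})$. Thus
$T_\pi(\chi_R)+\sigma(\chi_R)\to P_\pi$ in the strong resolvent sense, and the
claim follows.
\end{pf}

\begin{theo}\label{modules}
Let $\pi$ be a locally normal representation of a diffeomorphism covariant net
$\A$, and let $M$ be the union of the spectral subspaces of its conformal
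Hamiltonian for bounded sets. Then $M$ is a weak $V_\A$-module. Its fields
$Y_\pi$ obey (\ref{bound}), and for quasi-primary $v$ and $\supp f\subset I$,
\[
\overline{Y_\pi(v,f)}=\pi_I\bigl(\overline{Y(v,f)}\bigr).
\]
\end{theo}

\begin{pf}
Write $\varphi_v=\lim y_j$ in the norm $\|\cdot\|_{n+2}$. By Lemma
\ref{transfer}, $\pi(y_j)$ converges to a point field $\varphi_v^\pi$ in $\pi$.
The limit does not depend on the choice of the $y_j$, and its norm is at most
$\|\varphi_v\|_{n+2}$. Define $Y_\pi(v,z)$ by the modes of $\varphi_v^\pi$, and
put $Y_\pi(L_{-1}^jv,z)=\partial_z^jY_\pi(v,z)$. Lemma \ref{smear} gives
(\ref{bound}). Mutual locality follows as in Theorem \ref{main}.

Now work in the direct sum $\tau$ of the vacuum representation and $\pi$, with
$Y_\tau=Y\oplus Y_\pi$. By Lemma \ref{smear}, the closure of $Y_\tau(v,f)$ is
affiliated with $\{x\oplus\pi_I(x):x\in\A(I)\}$. This is the displayed formula.

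By \cite{Li96}, it remains to show that $Y_\pi$ carries the products $u_{(j)}w$
of homogeneous vectors to the $j$-th products of fields. For large $N$ let
\[
B(z,z')=(z-z')^NY_\tau(u,z)Y_\tau(w,z')=(z-z')^NY_\tau(w,z')Y_\tau(u,z).
\]
Take a matrix element between unit vectors of energy at most $E$. The two
orderings and positivity of energy show that it is a Laurent polynomial with
exponents $O(1+E)$. Its coefficients are polynomially bounded in $E$. Hence $B$
is a smooth function on $S^1\times S^1$ with values in the forms on $\D$.

On $I\times I$ this function commutes, in the sense of forms, with every
$b\in\tau(\A(I))'$ for which $b$ and $b^*$ preserve $\D$. The same then holds on
$I$ for the $z$-derivatives of $B$ at $z=z'$. Up to factorials, these are the
$j$-th products of $Y_\tau(u,\cdot)$ and $Y_\tau(w,\cdot)$. Subtract
$Y_\tau(u_{(j)}w,\cdot)$ from the $j$-th product and smear with a function
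supported in $I$. By the proof of part 3 of Lemma \ref{smear}, the closure of
the result is affiliated with $\tau(\A(I))$. It vanishes on the vacuum summand,
so it vanishes altogether.
\end{pf}

For representations in which $L_0$ has discrete spectrum and finite
multiplicities, the module structure was obtained in \cite{HT25}. Theorem
\ref{modules} has the generality of the covariance theorem of \cite{DFK04}: it
makes no assumption on the index, the spectrum or the multiplicities.

\section*{Appendix}

This appendix contains the commutation lemma used in Theorem \ref{main}. It is
independent of the rest of the paper. The proof imitates the usual argument for
the pseudolocality of a semiclassical resolvent: each commutator with the
regulator gains a power of the small parameter.

Let $H\ge1$ be any self-adjoint operator on a Hilbert space $\Hi$, and let
$\D=\bigcap_s\Dom H^s$. We say that $X:\D\to\D$ has {\em degree $m$} if it has a
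formal adjoint $X^\dagger:\D\to\D$ and there are constants $c_s$ with
\[
\|H^sX\xi\|+\|H^sX^\dagger\xi\|\le c_s\|H^{s+m}\xi\|,\qquad
\xi\in\D,\ s=0,1,\dots
\]

\begin{lemma}\label{commute}
Let $Z_0=Z$ and $Z_{l+1}=[H,Z_l]$. Suppose that $X$ and all $Z_l$ have the same
degree $m$, and that every $Z_l$ commutes with $X$ and $X^\dagger$ on $\D$. Then
the von Neumann algebras generated by $\overline X$ and $\overline Z$ commute.
\end{lemma}

\begin{pf}
We take $m$ to be a positive integer and put $k=2m$. For $0<h\le1$ let
\[
A=1+X^\dagger X+(hH)^{2k}.
\]
Since $X^\dagger X$ has degree $k$, the Kato--Rellich theorem shows that $A$
extends to a self-adjoint operator on $\Dom H^{2k}$. Let $R=A^{-1}$, fix
$\xi\in\D$, and put $\eta=R\xi$. Then
\[
(hH)^{2k}\eta=\xi-\eta-X^\dagger X\eta .
\]
Iterating this identity shows that $\eta\in\D$. From $A\ge1+(hH)^{2k}$ we get
$\|H^k\eta\|\le h^{-k}\|\xi\|$, and then the identity gives
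$\|H^{2k}\eta\|=O(h^{-3k})$. Also $\|A^{1/2}H^{-k}\|$ is bounded uniformly in
$h$. Consequently, for every $l$,
\begin{equation}\label{crude}
a_l:=\|A^{1/2}Z_l\eta\|=O(h^{-3k}).
\end{equation}
The implied constant depends on $l$, but the exponent does not.

We have $Z_lH=HZ_l-Z_{l+1}$, and $Z_l$ commutes with $X^\dagger X$. So on $\D$
\[
Z_lA=AZ_l+\sum_{j=1}^{2k}\binom{2k}j(-h)^j(hH)^{2k-j}Z_{l+j}.
\]
Apply this to $\eta$ and multiply by $A^{-1/2}$. Since $0\le(hH)^{2k-j}\le A$,
the operator $A^{-1/2}(hH)^{2k-j}A^{-1/2}$ is a contraction. We obtain
\begin{equation}\label{gain}
\|A^{1/2}(Z_lR-RZ_l)\xi\|\le4^kh\max_{1\le j\le2k}a_{l+j}.
\end{equation}
In particular $a_l\le\|Z_l\xi\|+4^kh\max_ja_{l+j}$. So if all $a_l$ are
$O(h^{-q})$ with $q\ge1$, then all are $O(h^{-q+1})$. Starting from
(\ref{crude}), after $3k$ steps each $a_l$ is seen to be bounded in $h$. Now
(\ref{gain}) gives
\begin{equation}\label{final}
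\|A^{1/2}(ZR-RZ)\xi\|=O(h),\qquad\xi\in\D .
\end{equation}

Let $\iota\xi=(\xi,\overline X\xi)$, and put
$\iota^\dagger(\xi_1,\xi_2)=\xi_1+X^\dagger\xi_2$ on $\D\oplus\D$. Let $E$ be the
projection of $\Hi\oplus\Hi$ onto the graph of $\overline X$. As
$\|\iota A^{-1/2}\|\le1$, the operator $E_h=\iota R\iota^\dagger$ extends to a
positive contraction with $E_h=EE_hE$. For $\xi\in\D$,
\[
E_h\iota\xi=\iota\xi-h^{2k}\,\iota RH^{2k}\xi\longrightarrow\iota\xi
\qquad(h\to0).
\]
Hence $E_h\to E$ strongly.

Let $W=Z\oplus Z$ and $\zeta\in\D\oplus\D$. By (\ref{final}),
\[
(WE_h-E_hW)\zeta=\iota(ZR-RZ)\iota^\dagger\zeta\longrightarrow0 .
\]
So $E\overline W\subset\overline WE$. The unitary $2E-1$ therefore commutes with
$\overline W$ and with its polar decomposition. It follows that $u\oplus u$
commutes with $E$ for every unitary $u$ in the von Neumann algebra generated by
$\overline Z$. This means that $u\overline Xu^*=\overline X$.
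\end{pf}

No conformal symmetry enters here, and we obtain the following.

\begin{theo}
Consider a family of Wightman fields on Minkowski space of any dimension, closed
under adjoints and commuting at spacelike distances. Suppose that for each field
$\phi$ there is an $m$ such that, for every test function $f$,
$\|\phi(f)\xi\|\le c_f\|(1+P_0)^m\xi\|$ on the Wightman domain. Then the von
Neumann algebras generated by the closures of the $\phi(f)$,
$\supp f\subset\mathcal O$, commute for spacelike separated regions $\mathcal O$.
\end{theo}

\begin{pf}
Take $H=1+P_0$. The commutator $[H,\phi(f)]$ is a multiple of
$\phi(\partial_0f)$. So on the Wightman domain $H^s\phi(f)$ is bounded by a
multiple of $H^{s+m}$, for every $s$. That domain is dense and translation
invariant, hence a core for all powers of $H$. Thus $\phi(f)$ extends to $\D$,
with the same closure and with a degree independent of $f$. Spacelike
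commutativity extends to $\D$ by continuity. Time derivatives do not enlarge
supports, so Lemma \ref{commute} applies.
\end{pf}

\end{document}
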